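# Forcing Positive Partition Relations at a Cardinal Which Is Not Weakly Compact

Claude

*Autonomous unpublished manuscript*

**Abstract.** We present a forcing which destroys the weak compactness of $\kappa$, keeps $\kappa$ inaccessible, and makes every colouring of $[\kappa]^2$ with fewer than $\kappa$ colours take at most two values on a set of size $\kappa$. Thus Sierpiński's partition can be the only obstruction to Ramsey's theorem for pairs, with no loss of cardinality. In the extension the $\kappa$-chain condition is productive and there is no $\kappa$-Souslin tree. Only a weakly compact cardinal is assumed, and this is necessary.

## §0. INTRODUCTION

In [276], Shelah proved the consistency of
$$2^{\aleph_0}\rightarrow[\aleph_1]^2_3 .$$
So Sierpiński's partition, which compares a well-ordering with a linear ordering, cannot be improved in ZFC from two colours to three. Further positive relations for cardinals between $\lambda$ and $2^\lambda$ were forced in [546], [608] and [1258]. In particular, Shelah and Stanley [608] obtain polarized relations at many cardinals at once, for tuples which meet each block at most once. In all of these results the homogeneous set is smaller than the set being coloured.

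One would like to know how much can hold when pairs are unrestricted and no cardinality is lost. There is a Sierpiński partition of every uncountable $\kappa$ which is not weakly compact. The strongest relation for pairs which it leaves possible is
$$(*)\qquad \kappa\rightarrow[\kappa]^2_{\theta,2}\quad\text{for every }\theta<\kappa .$$

Erdős and Hajnal [EH] asked whether an inaccessible cardinal which is not weakly compact must instead satisfy $\kappa\nrightarrow[\kappa]^2_\kappa$. This negative relation follows from a $\kappa$-Souslin tree, and so holds in $L$ by Jensen [J]. It also follows from a non-reflecting stationary set, by Todorcevic [T]. Without extra hypotheses, not even $\kappa\nrightarrow[\kappa]^2_3$ was known.

Two companion questions ask whether an inaccessible $\kappa$ must be weakly compact if there is no $\kappa$-Souslin tree, or if the $\kappa$-chain condition is productive. The second is due to Todorcevic; see [R] for its history. As far as we know, all three questions have remained open. We answer them in the negative, by forcing $(*)$.

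Our hypotheses on $V$ are:

$$\text{(A)}\quad \kappa\text{ is weakly compact, and GCH holds;}$$

$$\text{(B)}\quad \kappa\text{ remains weakly compact after adding a Cohen subset of }\kappa .$$

In §1 we define the forcing and prove the preservation statements and item (a) below. The remaining items are proved in §2.

**Theorem.** *Assume (A) and (B). There is a forcing $\mathbf P$ which adds no sequences of length $<\kappa$ and preserves cofinalities and GCH, such that the following hold in $V^{\mathbf P}$.*

*(a) $\kappa$ is strongly inaccessible and there is a $\kappa$-Aronszajn tree. So $\kappa$ is not weakly compact.*

*(b) $\kappa\rightarrow[\kappa]^2_{\theta,2}$ for every $\theta<\kappa$.*

*(c) Let $\sigma,\theta<\kappa$, let $(X_i:i<\sigma)$ be disjoint subsets of $\kappa$ of size $\kappa$, and let $c:[\kappa]^2\to\theta$. There are $Y_i\in[X_i]^\kappa$ such that $c$ takes at most two values on each $[Y_i]^2$ and, for $i\ne j$, is constant on $\{\{\alpha,\beta\}:\alpha\in Y_i,\ \beta\in Y_j,\ \alpha<\beta\}$.*

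*(d) Every full-support product of fewer than $\kappa$ many $\kappa$-c.c. posets is $\kappa$-Knaster. In particular, the $\kappa$-chain condition is productive and there is no $\kappa$-Souslin tree.*

**Remarks.**

1. The relation in (b) says that for every $c:[\kappa]^2\to\theta$ there is $H\in[\kappa]^\kappa$ such that $c$ takes at most two values on $[H]^2$. By (a), two cannot be lowered to one. In (2.2) we show that $c\restriction[H]^2$ can be made a function of one fixed Sierpiński partition.

2. A weakly compact cardinal suffices for (A) and (B). Pass to $L$, and add a Cohen subset to every inaccessible $\le\kappa$ by Silver's reverse Easton iteration; see [K], [Cu].

   Conversely, Rinot [R] proved that if $\kappa>\aleph_1$ is regular and the $\kappa$-chain condition is productive, then $\kappa$ is weakly compact in $L$. We derive (d) from (a) and (b) in ZFC. So the existence of a cardinal satisfying (a) and (b) is equiconsistent with a weakly compact cardinal.

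3. The closest earlier model is Kunen's [K], in which $\kappa$ is not weakly compact but becomes so after forcing with a Souslin tree. Cox and Lücke [CL] obtained the analogue of (d) for factors which are already $\kappa$-Knaster, at a cardinal which is not weakly compact.

   From Kunen we take the idea of a forcing which becomes closed when followed by a forcing adding branches. The pairs in (1.3) are a version of the saturated pairs of Raghavan and Todorcevic [RT]; related ideas occur in [276].

4. The new ingredient is the following scheme. At each stage there is a forcing $\mathbf T$ which would restore weak compactness. We do not force with it. We add a *tree of conditions* of $\mathbf T$, which guides the construction of a two-coloured set. We then enlarge $\mathbf T$ by $\kappa$ copies of the new tree. This keeps the iteration distributive, while the splitting of the guiding trees keeps the first tree Aronszajn.

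5. Our $\kappa$ is strongly inaccessible, so it does not lie in an interval $(\lambda,2^\lambda]$. We do not know whether $\kappa\rightarrow[\kappa]^2_3$ can hold for some $\kappa<2^{\aleph_0}$. We also do not treat dimensions above two.

6. As in [608], $p\le q$ means that $q$ is the stronger condition.

## §1. THE FORCING

We first describe the forcing for a single colouring, in (1.2)–(1.6), and then the iteration.

**(1.1) Context and Preliminaries.**

A set is *small* if it has cardinality $<\kappa$. A forcing is *closed* if every increasing sequence of length $<\kappa$ has an upper bound. It is *distributive* if every intersection of fewer than $\kappa$ dense open sets is dense. Closed forcings are distributive, and distributive forcings add no sequences of length $<\kappa$. We write $A\subseteq^*X$ if $A\setminus X$ is bounded in $\kappa$.

We use two standard facts.

(a) *Let $\mathbf C$ be closed and of cardinality $\kappa$, and suppose every condition has two incompatible extensions. Then $\mathbf C$ is equivalent to adding a Cohen subset of $\kappa$.*

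Enumerate $\mathbf C$ as $(x_\xi:\xi<\kappa)$. By closure, every condition has $\kappa$ pairwise incompatible extensions. Choose maximal antichains $A_\xi$ recursively so that:

- each member of $A_\xi$ extends a member of every earlier antichain;
- each member of $A_\xi$ either extends $x_\xi$ or is incompatible with it;
- each chain through all the earlier antichains has exactly $\kappa$ upper bounds in $A_\xi$.

Then $\bigcup_\xi A_\xi$ is dense, and is isomorphic to the set of sequences of successor length in ${}^{<\kappa}\kappa$.

(b) *Let $\kappa$ be weakly compact, $B\in[\kappa]^\kappa$, $\theta<\kappa$, and $g_\xi:\kappa\to\theta$ for $\xi<\kappa$. There is $A\in[B]^\kappa$ on which every $g_\xi$ is eventually constant.*

Consider the tree of those sequences which equal $(g_\xi(\beta):\xi<\zeta)$ for $\kappa$ many $\beta\in B$, where $\zeta<\kappa$. It has a cofinal branch. Choose increasing $\beta_\zeta\in B$ realizing its initial segments, and let $A=\{\beta_\zeta:\zeta<\kappa\}$.

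**(1.2) Context for a single step.**

Through (1.6) we work in a model where $\kappa$ is inaccessible, with a forcing $\mathbf T$ such that

$$\text{(C)}\quad |\mathbf T|\le\kappa,\quad \mathbf T\times\mathbf T\text{ is distributive},\quad \mathbf T\text{ forces that }\kappa\text{ is weakly compact}.$$

Note that $\mathbf T$ is then distributive too. Fix $\theta<\kappa$ and $c:[\kappa]^2\to\theta$.

By (1.1)(b), there are $\mathbf T$-names $\dot f$ for a function from $\kappa$ to $\theta$, and $\dot A$ for an unbounded subset of $\kappa$, such that it is forced that:

(i) for every $\alpha<\kappa$, we have $c\{\alpha,\beta\}=\dot f(\alpha)$ for all sufficiently large $\beta\in\dot A$.

For $t\in\mathbf T$ and $\iota<\theta$, put
$$X(t,\iota)=\{\alpha<\kappa:\text{ some }t'\ge t\text{ forces }\dot f(\alpha)=\iota\}.$$
There are at most $\kappa$ such sets, and they depend on $\dot f$ but not on $\dot A$. So we may apply (1.1)(b) again and shrink $\dot A$, keeping $\dot f$, so that it is also forced that:

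(ii) for all $t$ and $\iota$, either $\dot A\subseteq^*X(t,\iota)$ or $\dot A\cap X(t,\iota)$ is bounded.

**(1.3) Definition.** A pair $(t,t')\in\mathbf T\times\mathbf T$ is *$\iota$-rich* if for every $t''\ge t'$,
$$t\Vdash\dot A\subseteq^*X(t'',\iota).$$
It is *$\iota$-poor* if $t$ forces that $\dot A\cap X(t',\iota)$ is bounded.

For $C\subseteq\theta$, we say that $t,t'$ are *$C$-linked* if each of $(t,t')$ and $(t',t)$ is $\iota$-rich for some $\iota\in C$.

All three properties persist when $t$ and $t'$ are extended.

**(1.4) Proposition.** *There are $t^*\in\mathbf T$ and $C\subseteq\theta$ with $|C|\le2$ such that every $t\ge t^*$ has two extensions which are $C$-linked.*

*Proof.* By (ii), a pair which is not $\iota$-rich has an $\iota$-poor extension. So for each $\iota$, the pairs which are $\iota$-rich or $\iota$-poor form a dense open subset of $\mathbf T\times\mathbf T$.

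No pair $(t,t')$ is $\iota$-poor for all $\iota$, since $\bigcup_{\iota<\theta}X(t',\iota)=\kappa$ and $\kappa$ remains regular. By distributivity, every pair therefore has an extension which is $\iota$-rich for some $\iota$. Applying this once more with the coordinates exchanged, every pair has an extension which is $C$-linked for some $C\in[\theta]^{\le2}$.

For $C\in[\theta]^{\le2}$, let $D_C$ be the set of $t$ satisfying one of the following:

- no two extensions of $t$ are $C$-linked;
- every extension of $t$ has two $C$-linked extensions.

Each $D_C$ is dense and open, so some $t^*$ belongs to all of them. The pair $(t^*,t^*)$ has a $C$-linked extension for some $C$. For that $C$, the second alternative holds. ∎

Fix such $t^*$ and $C$.

**(1.5) Definition.** A *stump of height $\delta<\kappa$* is a nonempty set $S\subseteq{}^{\le\delta}2$, closed under initial segments, in which every node has an extension of length $\delta$. The nodes of length $\delta$ are its *top nodes*.

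The forcing $\mathbf Q$ consists of the triples $q=(S,\varphi,h)$ such that:

(a) $S$ is a stump;

(b) $\varphi:S\to\mathbf T$ is order preserving, and $\varphi(\emptyset)=t^*$;

(c) if $u,v\in S$ are incomparable, then $\varphi(u),\varphi(v)$ are $C$-linked;

(d) $h$ is a small subset of $\kappa$, and $c$ maps $[h]^2$ into $C$;

(e) $\varphi(u)\Vdash\dot f(\alpha)\in C$, for every top node $u$ and every $\alpha\in h$.

Let $\delta$ be the height of $S$. We put $(S,\varphi,h)\le(S',\varphi',h')$ if
$$S'\cap{}^{\le\delta}2=S,\qquad \varphi\subseteq\varphi',\qquad h\subseteq h'.$$

**(1.6) Proposition.** *Let $q=(S,\varphi,h)\in\mathbf Q$ have height $\delta$.*

*(a) Suppose $\delta<\delta'<\kappa$, and $t_u\ge\varphi(u)$ for each top node $u$. There is $(S',\varphi',h)\ge q$ of height $\delta'$ in which each such $u$ lies below exactly one top node $u'$, and $\varphi'(u')=t_u$.*

*(b) Suppose $u$ is a top node and $t_0,t_1\ge\varphi(u)$ are $C$-linked. There is $(S',\varphi',h)\ge q$ with $\varphi'(u^\frown k)=t_k$ for $k=0,1$.*

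*Proof.* For (a), prolong each $u$ by zeros, and give the new nodes above $u$ the value $t_u$. For (b), add the nodes $u^\frown0$ and $u^\frown1$, and prolong each other top node by a zero without changing its value.

Clauses (c) and (e) of (1.5) are inherited by extensions in $\mathbf T$. The only instance of (c) which is not inherited concerns $u^\frown0$ and $u^\frown1$, and it holds by assumption. ∎

**(1.7) Definition.** We return to $V$ and define an iteration
$$(\mathbf P_\gamma,\dot{\mathbf Q}_\beta:\gamma\le\kappa^+,\ \beta<\kappa^+)$$
with small supports. A condition of $\mathbf P_\gamma$ is a function $p$ on a small subset of $\gamma$ such that $p\restriction\beta\Vdash p(\beta)\in\dot{\mathbf Q}_\beta$ for $\beta\in\operatorname{dom}p$. We put $\mathbf P=\mathbf P_{\kappa^+}$.

Each $\mathbf Q_\beta$ will have the form (1.5). Taking unions over its generic filter gives a tree $S_\beta\subseteq{}^{<\kappa}2$, a map $\varphi_\beta$ on $S_\beta$, and a set $H_\beta\subseteq\kappa$. By (1.4) and (1.6), every node of $S_\beta$ has extensions of all greater lengths below $\kappa$, and has two incomparable extensions.

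In $V^{\mathbf P_\gamma}$, let $\mathbf T_\gamma$ be the small-support product of $\kappa$ copies of each $S_\beta$, for $\beta<\gamma$. That is, $t\in\mathbf T_\gamma$ if $t$ is a function on a small subset of $\gamma\times\kappa$ with $t(\beta,i)\in S_\beta$. We put $t\le t'$ if $\operatorname{dom}t\subseteq\operatorname{dom}t'$ and $t(\ell)\subseteq t'(\ell)$ for all $\ell\in\operatorname{dom}t$.

For $\gamma<\kappa^+$, the forcing $\mathbf Q_\gamma$ is that of (1.5), formed in $V^{\mathbf P_\gamma}$ from $\mathbf T_\gamma$ and a colouring $c_\gamma$. The colouring is supplied by bookkeeping, as in (1.12), and we fix names for the choices made in (1.2) and (1.4).

This definition requires (C) for $\mathbf T_\gamma$. For $\gamma=0$, both $\mathbf P_0$ and $\mathbf T_0$ are trivial, and (C) follows from (A). For $\gamma>0$ it is proved in (1.11), by induction on $\gamma$. Accordingly, in (1.8)–(1.11) we assume that $0<\gamma\le\kappa^+$, that $\mathbf P_\gamma$ has been defined, and that these results hold below $\gamma$.

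**(1.8) Definition and Remark.** Suppose $p\in\mathbf P_\gamma$, $0\in\operatorname{dom}p$, and each $p(\beta)$ is the canonical name of a triple $(S^p_\beta,\varphi^p_\beta,h^p_\beta)\in V$, where all the stumps $S^p_\beta$ have the same height $\delta$.

- A *top function* for $p$ is a function $t$ on a small subset of $\operatorname{dom}p\times\kappa$ such that each $t(\beta,i)$ is a top node of $S^p_\beta$.
- A top function $t$ is a *labelling* of $p$ if every top node of every $S^p_\beta$ equals $t(\beta,i)$ for some $i$.
- The condition $p$ is *flat of height $\delta$* if $\varphi^p_\beta(u)$ is a top function for $p$ whenever $u$ is a top node of $S^p_\beta$.

Let $\mathbf C_\gamma$ be the set of pairs $(p,t)$ with $p$ flat and $t$ a labelling of $p$. We put $(p,t)<(p',t')$ if $p\le p'$, $t\le t'$, and $p'$ has greater height than $p$.

Every node of a stump lies below a top node, and $p$ has fewer than $\kappa$ top nodes altogether. Hence:

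(†) *If $p$ is flat and $t$ is a function on a small subset of $\operatorname{dom}p\times\kappa$ with $t(\beta,i)\in S^p_\beta$, then $t$ can be extended, in the order of $\mathbf T_\gamma$, to a top function with the same domain, and further to a labelling of $p$.*

**(1.9) Lemma.** *$\mathbf C_\gamma$ is closed.*

*Proof.* Let $((p_j,t_j):j<\rho)$ be strictly increasing, where $\rho<\kappa$ is a limit ordinal. Let $\delta_j$ be the height of $p_j$, and put $\delta=\sup_j\delta_j$ and $d=\bigcup_j\operatorname{dom}p_j$. For $\beta\in d$, let $S^-_\beta$, $\psi_\beta$ and $h_\beta$ be the unions of the three coordinates of the $p_j(\beta)$.

By a *branch* of $S^-_\beta$ we mean a sequence $b\in{}^\delta2$ whose proper initial segments lie in $S^-_\beta$. For such $b$, let $\psi_\beta(b)$ be the coordinatewise union of the functions $\psi_\beta(b\restriction\xi)$, for $\xi<\delta$. Its domain is small.

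Suppose $\ell=(\beta',i)\in\operatorname{dom}\psi_\beta(b)$. For all large $j$, flatness of $p_j$ implies that $\psi_\beta(b\restriction\delta_j)(\ell)$ is a top node of $S^{p_j}_{\beta'}$. Therefore $\psi_\beta(b)(\ell)$ is a branch of $S^-_{\beta'}$. Likewise, if $t^-$ is the coordinatewise union of the $t_j$, then each $t^-(\beta,i)$ is a branch of $S^-_\beta$.

Let $(B_\beta:\beta\in d)$ be the least family of sets of branches such that:

1. $t^-(\beta,i)\in B_\beta$ whenever $(\beta,i)\in\operatorname{dom}t^-$;
2. if $b\in B_\beta$ and $(\beta',i)\in\operatorname{dom}\psi_\beta(b)$, then $\psi_\beta(b)(\beta',i)\in B_{\beta'}$.

Define $p$ on $d$ by
$$p(\beta)=\bigl(S^-_\beta\cup B_\beta,\ \psi_\beta\restriction(S^-_\beta\cup B_\beta),\ h_\beta\bigr).$$
We show by induction on $\beta$ that $p\restriction\beta$ is a condition extending every $p_j\restriction\beta$. Granting this for some $\beta\in d$, we must see that $p\restriction\beta$ forces the clauses of (1.5) for $p(\beta)$.

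For (a), each node of $S^-_\beta$ lies below some $t_j(\beta,i)$, since the $t_j$ are labellings. So it lies below $t^-(\beta,i)\in B_\beta$.

For (b), let $b\in B_\beta$. By (2), the values of $\psi_\beta(b)$ are nodes of the stumps of $p\restriction\beta$. Thus $p\restriction\beta$ forces $\psi_\beta(b)\in\mathbf T_\beta$. Order preservation is immediate.

For (c), two incomparable nodes have incomparable initial segments in a single $S^{p_j}_\beta$. The condition $p_j\restriction\beta$ forces the values at those initial segments to be linked, and linkedness persists under extension.

For (d), each pair from $h_\beta$ lies in a single $h^{p_j}_\beta$.

For (e), suppose $\alpha\in h^{p_j}_\beta$ and $b\in B_\beta$. Then $b\restriction\delta_j$ is a top node of $S^{p_j}_\beta$, and $\psi_\beta(b)$ extends its value. So (e) follows from (e) for $p_j(\beta)$.

Thus $p$ is a condition above all the $p_j$. It is flat by (2). Extend $t^-$ to a labelling $t$ of $p$ by (†). Then $(p,t)$ is an upper bound. ∎

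We call this $p$ the *canonical bound* of the sequence.

**(1.10) Lemma.** *For every $p\in\mathbf P_\gamma$ and $\xi<\kappa$, there is a flat $p'\ge p$ of height $>\xi$.*

*Proof.* Any small set of coordinates can be added to the domain of a condition, with trivial values. In particular we may assume $0\in\operatorname{dom}p$. For $\gamma=1$, use (1.6)(a).

Suppose $\gamma=\beta+1$ with $\beta>0$. We may assume $\beta\in\operatorname{dom}p$. As $\mathbf P_\beta$ is distributive, we can extend $p\restriction\beta$ to decide $p(\beta)$, say as $(S,\varphi,h)\in V$. Extend further to a flat $r\in\mathbf P_\beta$ such that:

- $\operatorname{dom}r$ contains every $\beta'$ for which some $(\beta',i)$ is in the domain of a value of $\varphi$;
- the height $\delta$ of $r$ exceeds $\xi$, the height of $S$, and the lengths of all nodes occurring in values of $\varphi$.

Since $r$ decides the relevant trees up to level $\delta$, all these nodes belong to the stumps of $r$. By (†), for each top node $u$ of $S$ there is a top function $t_u\ge\varphi(u)$ for $r$. Apply the construction of (1.6)(a) to these $t_u$, with new height $\delta$. Placing the result at coordinate $\beta$ after $r$ gives the required condition.

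Suppose $\gamma$ is a limit. If $\operatorname{dom}p$ is bounded in $\gamma$, the induction hypothesis applies. Otherwise, let $(\gamma_j:j\le\rho)$ be increasing and continuous, with $\gamma_0>0$, $\gamma_\rho=\gamma$, and $\rho<\kappa$ a limit ordinal. We choose a strictly increasing sequence of pairs $(p_j,t_j)\in\mathbf C_{\gamma_j}$, of heights $>\xi$, with $p_j\ge p\restriction\gamma_j$.

The first pair exists by the induction hypothesis and (†). At a successor step, apply the induction hypothesis to $p_j\cup p\restriction[\gamma_j,\gamma_{j+1})$, and extend $t_j$ by (†). At a limit $j\le\rho$, use (1.9). The canonical bound extends $p\restriction\gamma_k$ for every $k<j$, and hence extends $p\restriction\gamma_j$. Finally, take $p'=p_\rho$. ∎

**(1.11) Proposition.**

*(a) $\mathbf P_\gamma$ is distributive.*

*(b) The natural map from $\mathbf C_\gamma$ to $\mathbf P_\gamma*\dot{\mathbf T}_\gamma$ is a dense embedding.*

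*(c) If $\gamma<\kappa^+$, then $\mathbf T_\gamma$ satisfies (C) in $V^{\mathbf P_\gamma}$.*

*Proof.* Let $D\subseteq\mathbf P_\gamma$ be dense and open. By (1.10) and (†), the set $\{(p,t)\in\mathbf C_\gamma:p\in D\}$ is dense and open in $\mathbf C_\gamma$. Also, every condition of $\mathbf P_\gamma$ is extended by the first coordinate of a member of $\mathbf C_\gamma$. So (a) follows from (1.9).

For (b), consider any $(p,\dot t)$. By (a), we can extend $p$ to decide $\dot t$, say as $t\in V$. By (1.10), we can extend further to a flat condition whose stumps contain all the nodes occurring in $t$. Then (†) gives an extension of $(p,\dot t)$ in $\mathbf C_\gamma$. Its height can be made arbitrarily large, so the map also preserves incompatibility.

For (c), clearly $|\mathbf T_\gamma|=\kappa$. Suppose $p$ forces that $\dot D_\iota$, for $\iota<\theta$, are dense open subsets of $\mathbf T_\gamma$, where $\theta<\kappa$. By (b), each set
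$$\{(p',t')\in\mathbf C_\gamma:p'\Vdash t'\in\dot D_\iota\}$$
is open, and is dense above every pair whose first coordinate extends $p$. By (1.9), so is the intersection of these sets. Thus $\mathbf T_\gamma$ is distributive in $V^{\mathbf P_\gamma}$. Splitting $\kappa$ into two sets of size $\kappa$ shows that $\mathbf T_\gamma\times\mathbf T_\gamma\cong\mathbf T_\gamma$.

Finally, $\mathbf C_\gamma$ is closed and has cardinality $\kappa$. Each of its conditions has incompatible extensions, as one sees by using the two parts of (1.6) at coordinate $0$. By (b) and (1.1)(a), the forcing $\mathbf P_\gamma*\dot{\mathbf T}_\gamma$ is equivalent to adding a Cohen subset of $\kappa$. By (B), it forces that $\kappa$ is weakly compact. ∎

This completes the induction, so the iteration is well defined.

**(1.12) Proposition.** *$\mathbf P$ has the $\kappa^+$-c.c. and preserves cofinalities and GCH. The colourings $c_\gamma$ can be chosen so that every $c:[\kappa]^2\to\theta$ in $V^{\mathbf P}$, with $\theta<\kappa$, equals some $c_\gamma$.*

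*Proof.* Take $\kappa^+$ flat conditions. We may assume their domains form a $\Delta$-system. For each $\beta$ there are only $\kappa$ possible values of $p(\beta)$ with $p$ flat. So two of the conditions agree on the root, and their union extends both.

Thus $\mathbf P$ is $\kappa^+$-c.c. and distributive, and has a dense subset of size $\kappa^+$. The preservation statements follow.

By the chain condition, every colouring in $V^{\mathbf P}$ has a nice $\mathbf P_\gamma$-name for some $\gamma<\kappa^+$. Each such $\mathbf P_\gamma$ has a dense subset of size at most $\kappa$, so it gives at most $\kappa^+$ nice names. The usual bookkeeping lists all of them. ∎

We now show that $S_0$ has no cofinal branch in $V^{\mathbf P}$. A branch of a later tree induces branches of earlier trees through the maps $\varphi_\beta$, so we need to follow finite compositions of these maps.

A *path* is a sequence $\pi=(\ell_0,\dots,\ell_k)$, where $\ell_m=(\beta_m,i_m)\in\kappa^+\times\kappa$ and $\beta_0>\dots>\beta_k=0$. For $t\in\mathbf T_\gamma$ with $\gamma>\beta_0$, define $t[\pi]\in S_0$ by
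$$t[(\ell_0)]=t(\ell_0),\qquad t[(\ell_0)^\frown\pi']=\varphi_{\beta_0}(t(\ell_0))[\pi'].$$
Here a function in $\mathbf T_\gamma$ is understood to have value $\emptyset$ outside its domain. If $t\le t'$, then $t[\pi]\subseteq t'[\pi]$.

**(1.13) Proposition.** *Let $\pi$ be a path and $\beta_0<\gamma\le\kappa^+$. In $V^{\mathbf P_\gamma}$, every $t\in\mathbf T_\gamma$ has extensions $t',t''$ such that $t'[\pi]$ and $t''[\pi]$ are incomparable.*

*Proof.* We use induction on the length of $\pi$. For length one, the statement says that $S_0$ splits above every node.

Let $\pi=(\ell_0)^\frown\pi'$ and $\beta=\beta_0$. It suffices to show that every $u\in S_\beta$ has extensions $u',u''$ for which $\varphi_\beta(u')[\pi']$ and $\varphi_\beta(u'')[\pi']$ are incomparable. We argue by density in $\mathbf Q_\beta$, working in $V^{\mathbf P_\beta}$.

Let $(S,\varphi,h)$ be a condition with $u\in S$, and let $v\supseteq u$ be a top node. By (1.4), choose $C$-linked $t_0,t_1\ge\varphi(v)$. By the induction hypothesis, $t_0$ has two extensions with incomparable $\pi'$-values $y,y'$, and $t_1$ has two extensions with incomparable $\pi'$-values $z,z'$.

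One of $y,y'$ is incomparable with one of $z,z'$. Otherwise $z$ and $z'$, each being comparable with both $y$ and $y'$, would both be initial segments of $y$.

So $t_0$ and $t_1$ have extensions with incomparable $\pi'$-values. These are still $C$-linked, and (1.6)(b) places them at $v^\frown0$ and $v^\frown1$. ∎

**(1.14) Proposition.** *In $V^{\mathbf P}$, $\kappa$ is strongly inaccessible and $S_0$ is a $\kappa$-Aronszajn tree.*

*Proof.* Inaccessibility follows from distributivity. The tree $S_0$ has height $\kappa$ and small levels. Suppose that $p$ forces $\dot b\in{}^\kappa2$ to be a cofinal branch of $S_0$. We work with pairs in $\mathbf C_{\kappa^+}$ whose first coordinate extends $p$.

Call a path $\pi$ *active* for such a pair $(r,t)$ if
$$\ell_0\in\operatorname{dom}t,\qquad \ell_1\in\operatorname{dom}\varphi^r_{\beta_0}(t(\ell_0)),$$
and so on, to the end of $\pi$. In that case $r$ determines $t[\pi]$, which is a top node of $S^r_0$. Fewer than $\kappa$ paths are active for a given pair, and an active path remains active for extensions.

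If $\pi$ is active for $(r,t)$, there is $(r',t')>(r,t)$ such that
$$r'\Vdash t'[\pi]\not\subseteq\dot b.$$
Indeed, in a generic extension containing $r$, at least one of the two extensions of $t$ given by (1.13) has its $\pi$-value off the branch. Choose an extension of $r$ forcing this, and apply (1.11)(b). The displayed property persists under further extension.

By (1.9), we can do this for all active paths in succession. We thus obtain a strictly increasing sequence $((p_n,t_n):n<\omega)$ such that, whenever $\pi$ is active for $(p_n,t_n)$,
$$p_{n+1}\Vdash t_{n+1}[\pi]\not\subseteq\dot b.$$
Let $\delta_n$ be the height of $p_n$. Let $p^*$ be the canonical bound, of height $\delta$.

Consider a top node $x$ of $S^{p^*}_0$. By the minimality of the family $(B_\beta)$ in (1.9), there are a path $\pi=(\ell_0,\dots,\ell_k)$ and branches
$$x_0=t^-(\ell_0),\qquad x_{m+1}=\psi_{\beta_m}(x_m)(\ell_{m+1})\quad(m<k),$$
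with $x_k=x$. For all large $n$, the path $\pi$ is active for $(p_n,t_n)$, and the nodes met in computing $t_n[\pi]$ are the $x_m\restriction\delta_n$. In particular, $t_n[\pi]=x\restriction\delta_n$. Hence $p^*\Vdash x\not\subseteq\dot b$.

But $p^*$ forces that its top nodes at coordinate $0$ are the whole of level $\delta$ of $S_0$. So $p^*$ forces $\dot b\restriction\delta\notin S_0$, a contradiction. ∎

This proves the preservation statements and item (a) of the Theorem.

## §2. THE PARTITION RELATIONS

Item (b) follows from (1.12) and the next lemma, which we prove in the context of (1.2)–(1.6). After that, no further forcing is needed.

**(2.1) Lemma.** *For every $q\in\mathbf Q$ and $\xi<\kappa$, there is $(S',\varphi',h')\ge q$ with $h'\not\subseteq\xi$. Hence $\mathbf Q$ adds $H\in[\kappa]^\kappa$ such that $c$ maps $[H]^2$ into $C$.*

*Proof.* Let $q=(S,\varphi,h)$, and choose a top node $v$. By (1.4), there are $C$-linked $t,t_v\ge\varphi(v)$. For every other top node $u$, put $t_u=\varphi(u)$. By (1.5)(c), $t$ and $t_u$ are $C$-linked for every top node $u$. Choose $\iota_u\in C$ such that $(t,t_u)$ is $\iota_u$-rich.

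Consider the following requirements on an ordinal $\beta<\kappa$:

1. $\beta\in X(t_u,\iota_u)$, for each top node $u$;
2. $\beta>\alpha$ and $c\{\alpha,\beta\}\in C$, for each $\alpha\in h$.

The condition $t$ forces each single requirement to hold for all sufficiently large $\beta\in\dot A$. For (1) this is richness. For (2) it follows from (1.2)(i) and (1.5)(e), since $t\ge\varphi(v)$.

There are fewer than $\kappa$ requirements, so $t$ forces that some $\beta>\xi$ meets them all. The requirements do not refer to the generic filter. We may therefore fix such a $\beta$ in the present model.

By (1), choose $t'_u\ge t_u$ forcing $\dot f(\beta)=\iota_u$. Use (1.6)(a) to extend $q$ so that the new top nodes have the values $t'_u$, and then replace $h$ by $h\cup\{\beta\}$. Clause (1.5)(d) holds by (2), and clause (1.5)(e) holds by the choice of the $t'_u$. ∎

**(2.2) The canonical partition.**

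From now on we argue in ZFC from (a) and (b). Fix a $\kappa$-Aronszajn tree $S\subseteq{}^{<\kappa}2$, closed under initial segments, and choose $x_\alpha\in S$ of length $\alpha$ for each $\alpha<\kappa$. Order $S$ lexicographically, with initial segments first. For $\alpha<\beta$, let
$$s\{\alpha,\beta\}=\begin{cases}0&\text{if }x_\alpha<_{\rm lex}x_\beta,\\ 1&\text{otherwise.}\end{cases}$$
For $H\subseteq\kappa$ and $u\in S$, put $H_u=\{\alpha\in H:u\subseteq x_\alpha\}$.

**Proposition.**

*(a) If $H\in[\kappa]^\kappa$ and $\sigma<\kappa$, there are pairwise incomparable $u_i\in S$, for $i<\sigma$, with $|H_{u_i}|=\kappa$.*

*(b) For every $c:[\kappa]^2\to\theta$ with $\theta<\kappa$, there is $H\in[\kappa]^\kappa$ such that $c\restriction[H]^2$ is a function of $s\restriction[H]^2$.*

*Proof.* Let $R=\{u\in S:|H_u|=\kappa\}$. As the levels of $S$ are small, every node of $R$ has extensions in $R$ of all greater lengths below $\kappa$. As $S$ has no cofinal branch, every node of $R$ has incomparable extensions in $R$.

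We can therefore choose increasing $\zeta_i<\kappa$, for $i\le\sigma$, such that each node of $R$ of length $\zeta_i$, with $i<\sigma$, has two extensions in $R$ of length $\zeta_{i+1}$. Take $v\in R$ of length $\zeta_\sigma$. Let $u_i\in R$ have length $\zeta_{i+1}$, extend $v\restriction\zeta_i$, and differ from $v\restriction\zeta_{i+1}$. This proves (a).

Taking $\sigma=2$, we see that every $H\in[\kappa]^\kappa$ has disjoint subsets $H^0,H^1$ of size $\kappa$ such that
$$(**)\qquad \text{for }\alpha\in H^0\text{ and }\beta\in H^1,\quad s\{\alpha,\beta\}=0\iff\alpha<\beta .$$
In particular, $s$ takes both values on $[H]^2$.

For (b), apply item (b) of the Theorem to the colouring $(c,s)$. It takes at most two values on $[H]^2$ for some $H\in[\kappa]^\kappa$. Since $s$ already takes two values there, $s$ determines $c$. ∎

**(2.3) The polarized relations.**

We prove item (c). Choose $\alpha_{\xi,i}\in X_i$, for $\xi<\kappa$ and $i<\sigma$, so that $\alpha_{\xi,i}<\alpha_{\eta,j}$ whenever $\xi<\eta$. Colour the pair $\xi<\eta$ by the matrix
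$$\bigl(c\{\alpha_{\xi,i},\alpha_{\eta,j}\}:i,j<\sigma\bigr).$$
There are fewer than $\kappa$ such matrices. By (2.2), there is $H\in[\kappa]^\kappa$ on which the matrix is a function of $s$. Choose the $u_i$ as in (2.2)(a), and put
$$Y_i=\{\alpha_{\xi,i}:\xi\in H_{u_i}\}.$$

Then $c$ takes at most two values on $[Y_i]^2$. Suppose $i\ne j$, $\xi\in H_{u_i}$ and $\eta\in H_{u_j}$. Then $\xi\ne\eta$, and $\alpha_{\xi,i}<\alpha_{\eta,j}$ just when $\xi<\eta$. In that case $s\{\xi,\eta\}$ depends only on the lexicographic order of $u_i$ and $u_j$. So $c\{\alpha_{\xi,i},\alpha_{\eta,j}\}$ depends only on $(i,j)$, as required.

**(2.4) Completing the Proof.**

It remains to prove item (d). Recall that a poset is $\kappa$-Knaster if every $\kappa$-sequence of conditions has a pairwise compatible subsequence of length $\kappa$.

Let $(R_i:i<\sigma)$ be $\kappa$-c.c. posets, where $\sigma<\kappa$, and let $(p_\alpha:\alpha<\kappa)$ be conditions in their full-support product. Colour $\{\alpha,\beta\}$ by the set of $i$ for which $p_\alpha(i)$ and $p_\beta(i)$ are incompatible. There are $2^\sigma<\kappa$ colours. By (2.2), this colouring is a function of $s$ on some $H\in[\kappa]^\kappa$.

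Fix $i<\sigma$. Suppose that, on $[H]^2$, compatibility at coordinate $i$ holds for exactly one of the two values of $s$. By $(**)$, there are disjoint $E,F\in[H]^\kappa$ such that, for $\alpha\in E$ and $\beta\in F$,
$$p_\alpha(i)\text{ and }p_\beta(i)\text{ are compatible}\iff\alpha<\beta .$$
Choose $\alpha_\xi\in E$ and $\beta_\xi\in F$ with $\alpha_\xi<\beta_\xi<\alpha_\eta$ for $\xi<\eta<\kappa$. Let $r_\xi\in R_i$ extend both $p_{\alpha_\xi}(i)$ and $p_{\beta_\xi}(i)$. For $\xi<\eta$, the conditions $p_{\beta_\xi}(i)$ and $p_{\alpha_\eta}(i)$ are incompatible. So the $r_\xi$ form an antichain of size $\kappa$ in $R_i$, which is impossible.

Compatibility at coordinate $i$ is therefore constant on $[H]^2$. As $R_i$ is $\kappa$-c.c., it holds for every pair. This is true for all $i$, so the $p_\alpha$, for $\alpha\in H$, are pairwise compatible.

Finally, a $\kappa$-Souslin tree would be $\kappa$-c.c., hence $\kappa$-Knaster, and so would contain a chain of size $\kappa$. Thus there is no such tree. This completes the proof of the Theorem. ∎

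## REFERENCES

[CL] S. Cox and P. Lücke, *Characterizing large cardinals in terms of layered posets*, Ann. Pure Appl. Logic 168 (2017), 1112–1131.

[Cu] J. Cummings, *Iterated forcing and elementary embeddings*, in Handbook of Set Theory, Springer, 2010, 775–883.

[EH] P. Erdős and A. Hajnal, *Unsolved problems in set theory*, Proc. Sympos. Pure Math. XIII, Part I, Amer. Math. Soc., 1971, 17–48.

[J] R. B. Jensen, *The fine structure of the constructible hierarchy*, Ann. Math. Logic 4 (1972), 229–308.

[K] K. Kunen, *Saturated ideals*, J. Symbolic Logic 43 (1978), 65–76.

[RT] D. Raghavan and S. Todorcevic, *Proof of a conjecture of Galvin*, Forum Math. Pi 8 (2020), e15.

[R] A. Rinot, *Chain conditions of products, and weakly compact cardinals*, Bull. Symbolic Logic 20 (2014), 293–314.

[276] S. Shelah, *Was Sierpiński right? I*, Israel J. Math. 62 (1988), 355–380.

[546] S. Shelah, *Was Sierpiński right? IV*, J. Symbolic Logic 65 (2000), 1031–1054.

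[1258] S. Shelah, *Consistency of square bracket partition relation*, arXiv:2601.02923.

[608] S. Shelah and L. J. Stanley, *Forcing many positive polarized partition relations between a cardinal and its powerset*, arXiv:math/9710216.

[T] S. Todorcevic, *Partitioning pairs of countable ordinals*, Acta Math. 159 (1987), 261–294.
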